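\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Kbar}{{\overline K}}
\newcommand{\NS}{T_{\mathrm{NS}}}
\newcommand{\tT}{\widetilde T}
\newcommand{\tG}{\widetilde G}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Pfr}{\mathfrak{P}}
\newcommand{\afr}{\mathfrak{a}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\efr}{\mathfrak{e}}
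\newcommand{\qfr}{\mathfrak{q}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Lower order terms in Manin's conjecture]{Lower order terms in Manin's conjecture for compactifications of semidirect products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D45 (11G35, 14G05, 14M27)}

\begin{abstract}
We prove Manin's conjecture with all logarithmic terms and a power-saving error term for every smooth projective one-sided equivariant compactification of $\Ga\rtimes T$, where $T$ is any torus over any number field. The result extends to a class of groups $\Ga^n\rtimes T$ and to all big line bundles. It answers a question of Wang about the $ax+b$ group. As an application, we obtain a power saving for all nonsplit quartic del Pezzo surfaces of type $\mathbf A_3+\mathbf A_1$ over number fields, where Derenthal and Pieropan saved a fractional power of a logarithm.
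\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Manin's conjecture}

Let $X$ be a smooth projective geometrically rational variety over a number field $K$ of degree $d$, with $-K_X$ big and $X(K)\neq\emptyset$. Let $H$ be a height attached to a big line bundle $L$. Write $a_L$ for the least real number such that $a_LL+K_X$ lies in the effective cone, and $b_L$ for the codimension of the smallest face containing this class. The conjectures of Batyrev and Manin \cite{FMT,BM} concern the number $N_{U,H}(B)$ of rational points of height at most $B$ in a suitable open subset $U$. In their strong form, they ask for
\begin{equation}\label{eq:strong}
N_{U,H}(B)=B^{a_L}P_H(\log B)+O(B^{a_L-\delta}),
\end{equation}
with $\delta>0$ and a polynomial $P_H$ of degree $b_L-1$. For $L=-K_X$, we have $a_L=1$, the number $b_L$ is the rank of $\Pic(X)$, and Peyre \cite{Pey03} predicts the leading coefficient.

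The quartic del Pezzo surfaces of type $\mathbf A_3+\mathbf A_1$ have served as a test case for torsor methods over number fields. By \cite[Proposition~4.1]{DP}, they are the surfaces
\begin{equation}\label{eq:Sa}
S_a\colon\quad x_0x_4+x_1^2-ax_3^2=x_2x_3-x_4^2=0\qquad(a\in K^\times)
\end{equation}
in $\PP^4_K$. When $a$ is a square, the leading term of \eqref{eq:strong} was obtained over $\QQ$ in \cite{Der}, over imaginary quadratic fields in \cite{DF}, and over all number fields in \cite{FP}. When $a$ is not a square, Derenthal and Pieropan \cite[Theorem~1.1]{DP} proved
\begin{equation}\label{eq:DP}
N_{U,H}(B)=c_{S_a,H}B(\log B)^4+O(B(\log B)^{4-\frac1d+\epsilon})
\end{equation}
for the Weil height on the complement $U$ of the lines. We replace \eqref{eq:DP} by \eqref{eq:strong}. The only property of $S_a$ that we need is that $U$ is a group acting on it.

\subsection{Equivariant compactifications}

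An \emph{equivariant compactification} of a connected linear algebraic group $G$ is a projective variety containing $G$ as a dense open subset, to which the action of $G$ by right translations extends. Nothing is assumed about left translations.

Manin's conjecture is known for tori \cite{BT}. Power savings are known, for example, for split tori over $\QQ$ \cite{Bre} and for vector groups \cite{CLT02}. Unipotent groups are treated in \cite{ST} when both translation actions extend.

The smallest noncommutative case is the $ax+b$ group $\Ga\rtimes\Gm$. Tanimoto and Tschinkel \cite{TT} treated it over $\QQ$ under restrictions on the boundary. Wang \cite{Wang} found the leading term for all of its strictly split smooth compactifications over $\QQ$, with relative error $O(1/\log B)$ for smoothed counts. He left open the problem of a power-saving expansion \cite[\S1]{Wang}. Very recently, Takloo-Bighash, Tanimoto and Tschinkel \cite[Theorem~1]{TBTT} determined the leading term for all connected solvable groups over number fields. Their theorem has no error term, and it assumes a strict normal crossings boundary unless $G$ is a torus or unipotent.

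\subsection{Lower order terms}

Let $T$ be a torus over $K$, and let $\chi\colon T\to\Gm$ be a character defined over $K$. Let $V=\bigoplus_{k\in\ZZ}V_k$ be a vector group of dimension $n$, and let $T$ act on $V_k$ through $\chi^k$. Put
\[
G=V\rtimes T.
\]
We consider adelic metrics that are induced by a model at almost all places, locally constant at all finite places, and locally Lipschitz at the archimedean places. We call the resulting heights \emph{admissible}. Pullbacks of the Weil height are admissible.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth equivariant compactification of $G\neq1$ over a number field $K$. Assume at least one of the following:
\begin{enumerate}[label=(\alph*)]
\item $V_k=0$ for all $k<0$;
\item every irreducible component of $X\smallsetminus G$ is geometrically irreducible.
\end{enumerate}
Let $H$ be an admissible height attached to a big line bundle $L$. Then there is $\delta>0$ such that
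\[
Z(s)=\sum_{g\in G(K)}H(g)^{-s}
\]
converges for $\Re s>a_L$ and extends meromorphically to $\Re s>a_L-\delta$. Its only pole there is at $s=a_L$, and it has order $b_L$. Moreover,
\[
N_{G,H}(B)=B^{a_L}P_H(\log B)+O(B^{a_L-\delta})
\]
for a polynomial $P_H$ of degree $b_L-1$. If $L=-K_X$, the leading coefficient of $P_H$ is Peyre's constant.
\end{theorem}

Case (a) places no condition on $X$. The boundary may have arbitrary singularities and an arbitrary Galois action. This case contains all connected commutative linear groups and all connected solvable groups with one-dimensional unipotent radical. Hence \eqref{eq:strong} holds for \emph{every smooth surface that is an equivariant compactification of a linear algebraic group}, over every number field. In particular, this solves Wang's problem. Case (b) contains the split compactifications of $\Ga^n\rtimes\Gm$ with arbitrary weights.

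\begin{remark}
One would like to have Theorem~\ref{thm:main} for all connected solvable groups, and we do not prove this. Already for the weights $1,-1$ and a nonsplit boundary, our argument leads to sums of $\exp(2\pi i(\rho m/m'+\rho'm'/m))$. Here $\rho$ and $\rho'$ run through the roots of fixed polynomials of arbitrary degree modulo $m'$ and $m$, respectively. We cannot save a power in these sums. We also make no attempt to compute $\delta$.
\end{remark}

\subsection{Our application}

\begin{theorem}\label{thm:surfaces}
Let $K$ be a number field, and let $a\in\OO_K$ be a nonsquare. Let $U$ be the complement of the lines on $S_a$, and let $H$ be the exponential Weil height on $\PP^4_K$. There are $\delta>0$ and $c_0,\dots,c_3\in\RR$ such that
\[
N_{U,H}(B)=c_{S_a,H}B(\log B)^4+B\sum_{i=0}^3c_i(\log B)^i+O_{a,K}(B^{1-\delta}),
\]
where $c_{S_a,H}$ is Peyre's constant, as in \eqref{eq:DP}. More generally, \eqref{eq:strong} holds for every $a\in K^\times$, every big line bundle on the minimal desingularization of $S_a$, and every admissible height.
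\end{theorem}

The other types of del Pezzo surfaces that are geometrically compactifications of a group $\Ga\rtimes\Gm$ are listed in \cite[Theorem~1]{DL}.

\subsection{Strategy of proof}

In Sections~\ref{sec:torsors} and \ref{sec:param}, we lift the problem to universal torsors. Their coordinates are a vector $\xx\in V$ and one algebraic integer $u_j$ for each boundary component. As in \cite{Pey21,TBTT}, we prescribe the heights with respect to all line bundles at once. This amounts to prescribing the size $A_j$ of each $u_j$.

The first summation, in Section~\ref{sec:first}, is Poisson summation over $\xx$, as in \cite{CLT02,TT}. The local Fourier transforms are studied in Section~\ref{sec:functions}. At a prime dividing exactly one $u_j$ exactly once, the transform is that of a translated lattice, up to $O(\N\p^{-1/2})$. All other contacts with the boundary only require a volume bound, so normal crossings are not needed.

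The translations produce phases of the kind that Wang \cite{Wang} attaches to special divisors. On $S_a$, they involve the square roots of $a$ modulo a torsor variable. Like Wang, we use reciprocity and Weyl's inequality to treat them. In Section~\ref{sec:remaining}, we prove a dichotomy for every set of large variables. Either the polar parts of the local phases come from one global function, and then the total phase is smooth, or the sum cancels by a power.

We never evaluate the individual lower order terms. The dichotomy shows that the normalized count is almost unchanged when large variables are rescaled. Taking one finite difference for each edge of the dual effective cone then continues $Z(s)$. Section~\ref{sec:constant} identifies the leading constant.

\subsection{Notation}

We write $\Ad$ for the adeles of $K$, $K_\infty=K\otimes\RR$, and $\N$ for the absolute norm. The letter $\p$ denotes a prime of $K$, with valuation $v_\p$ and completed local ring $\OO_\p$. Put $\ee(y)=\exp(2\pi iy)$ and $\Tr=\Tr_{K/\QQ}$. Let $\psi=\psi_\infty\prod_\p\psi_\p$ be the standard character of $\Ad/K$, so that
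\begin{equation}\label{eq:reciprocity}
\prod_\p\psi_\p(\alpha)=\psi_\infty(-\alpha)=\ee(\Tr\alpha)\qquad(\alpha\in K).
\end{equation}
Local additive measures are self-dual. For an algebraic number or vector $\alpha$, we write $|\alpha|$ for the largest archimedean absolute value of its conjugates or their coordinates. For a function $f$, the quantity $\|f\|$ is its supremum norm plus its Lipschitz constant.

The letters $C$ and $\delta$ denote large and small positive constants that may change from line to line. They and all implied constants may depend on $K$, $X$, $H$, and on the set $\Omega$ and the compact support fixed at the end of Section~\ref{sec:param}.

\section{The varieties and their torsors}\label{sec:torsors}

\subsection{The boundary}

Write $g\in G$ as $g=\vv t=t\xx$ with $\vv,\xx\in V$ and $t\in T$, and put $z=\chi(t)^{-1}$. The graded components satisfy $\xx_k=z^k\vv_k$. For a linear form $\xi\in V^*$, we therefore have
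\begin{equation}\label{eq:xiz}
\xi(\xx)=\xi_z(\vv),\qquad\text{where }\ \xi_z(\vv):=\sum_kz^k\xi(\vv_k).
\end{equation}

Let $D_j$, for $j\in J$, be the irreducible components of the divisor $X\smallsetminus G$. For each $j$, choose a geometric component of $D_j$, with field of definition $K_j$ and valuation $\ord_j$. Put
\[
d_j=[K_j:\QQ],\qquad N_j=N_{K_j/K},\qquad n_j=\ord_j(z).
\]
We recall three standard facts; see \cite[\S1]{TT} and \cite[\S1]{TBTT}.
\begin{itemize}
\item The group $\Pic(X_\Kbar)$ is torsion free. It is the quotient of the free group on the geometric boundary components by the divisors of the characters of $T_\Kbar$.
\item The $D_j$ generate the effective cone $\Lambda\subset\Pic(X)_\RR$.
\item The left invariant form $\mathrm d\xx\dd^\times t$ has divisor $-\sum_j\kappa_jD_j$, with all $\kappa_j\ge1$.
\end{itemize}

\begin{lemma}\label{lem:basis}
For each $j$, there are $c_{j0}\in V(K_j)$ and a basis $c_{j1},\dots,c_{jn}$ of $V(K_j)$ with the following property. Define functions $\ell_{jl}$ by
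\[
\ell_{j0}=1,\qquad\vv=\sum_{l=0}^n\ell_{jl}c_{jl},
\]
and put $\mu_{jl}=\ord_j(\ell_{jl})$. Then, for $\alpha_0,\dots,\alpha_n\in\Kbar$,
\[
\ord_j\Big(\sum_l\alpha_l\ell_{jl}\Big)=\min\{\mu_{jl}:\alpha_l\ne0\}.
\]
\end{lemma}

\begin{proof}
The valuation $\ord_j$ filters the space of affine linear functions of $\vv$ by subspaces defined over $K_j$. Complete $1$ to a basis $1,\ell_{j1},\dots,\ell_{jn}$ that induces a basis of the associated graded space. Then $\ell_{j1},\dots,\ell_{jn}$ are affine coordinates on $V$, and they determine the $c_{jl}$.
\end{proof}

\subsection{Universal torsors}

Let $\tT=\prod_j\Res_{K_j/K}\Gm$. Dual to the presentation of $\Pic(X_\Kbar)$ is an exact sequence
\[
1\to\NS\to\tT\xrightarrow{\ \pi\ }T\to1,
\]
where $\NS$ is the N\'eron--Severi torus. The line bundles of the geometric boundary components define a $\tT$-torsor over $X$. On it, their canonical sections become functions $u=(u_j)_{j\in J}$, where $u_j$ has values in $\Res_{K_j/K}\mathbb A^1$. The map $t\pi(u)^{-1}$ extends to a morphism from this torsor to $T$, because its characters have no zeros or poles.

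The fiber $Y$ of this morphism over $\gamma\in T(K)$ is a universal torsor of $X$. Every universal torsor arises in this way, as $H^1(K,\tT)=0$. The preimage $Y^\circ\subset Y$ of $G$ is $V\times\tT$, with coordinates $(\xx,u)$ and $t=\gamma\pi(u)$. Its complement is the reduced divisor of $N(u):=\prod_jN_j(u_j)$. We have
\begin{equation}\label{eq:z}
z=\chi(\gamma)^{-1}\prod_jN_j(u_j)^{n_j}.
\end{equation}
With $u^{\kappa-1}:=\prod_jN_j(u_j)^{\kappa_j-1}$, the form
\[
\omega=u^{\kappa-1}\dd\xx\dd u
\]
is regular and nowhere zero on $Y$. Volumes in $Y$ are taken with respect to $\omega$.

Since the boundary components are $G$-stable, the group $\tG=V\rtimes\tT$ acts on $Y$. The subgroup $V$ translates $\xx$, and $r\in\tT$ acts by
\begin{equation}\label{eq:action}
(\xx,u)\mapsto(\pi(r)^{-1}\cdot\xx,\,ur).
\end{equation}
Thus $Y^\circ$ is $\tG$ with its right translations. Note that $\tT$ fixes $\vv$, and that $\NS$ is central in $\tG$ and fixes $z$.

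\subsection{The surfaces}

\begin{proof}[Deduction of Theorem~\ref{thm:surfaces} from Theorem~\ref{thm:main}]
Take $T=\Gm$, $\chi(t)=t$ and $V=V_1=\Ga$. The hyperplane $x_4=0$ cuts out the lines on $S_a$. Hence
\[
g\mapsto(az^2-\xx^2:\xx:z^{-1}:z:1)
\]
is an isomorphism from $G$ to $U$. The right translations by $b\in\Ga$ and by $r^{-1}\in\Gm$ are induced by the linear maps sending $(x_0:\dots:x_4)$ to
\[
(x_0-2bx_1-b^2x_4:x_1+bx_4:x_2:x_3:x_4),\qquad(r^2x_0:rx_1:r^{-1}x_2:rx_3:x_4).
\]
So $S_a$ is an equivariant compactification of $G$. The same holds for its minimal desingularization, which arises by repeatedly blowing up the singular locus. There, the Weil height is an admissible anticanonical height, and the Picard rank is $5$ if $a$ is not a square \cite[\S4]{DP}. Now apply case (a).
\end{proof}

\section{Parameterization}\label{sec:param}

Let $\Lambda^\vee\subset\Hom(\Pic(X),\RR)$ be the dual cone of $\Lambda$. Normalize the Lebesgue measure $\mathrm d\lambda$ by the lattice $\Hom(\Pic(X),\ZZ)$. For $\lambda\in\Hom(\Pic(X),\RR)$, put
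\[
A_j=A_j(\lambda)=\exp(\langle\lambda,D_j\rangle/d_j),\qquad B_\lambda=\exp\langle\lambda,-K_X\rangle=\prod_jA_j^{\kappa_jd_j}.
\]
Let $e^\lambda\in\tT(K_\infty)$ be the element that multiplies $u_j$ by $A_j$. It lies in $\NS(K_\infty)$, since $\lambda$ extends to a Galois invariant linear form on $\Pic(X_\Kbar)$. As the divisor of $z$ is principal, we have
\begin{equation}\label{eq:balance}
\prod_jA_j^{n_jd_j}=1.
\end{equation}

A \emph{weight} on $Y$ is a function $\Psi=w\otimes\one_\Omega$ on $Y(\Ad)$ of the following kind. The function $w$ on $Y(K_\infty)$ is Lipschitz with compact support. The set $\Omega=\prod_\p\Omega_\p$ is compact and open, with $\Omega_\p=\mathcal Y(\OO_\p)$ for a model $\mathcal Y$ and almost all $\p$. We define the normalized count
\[
\theta(\lambda;\Psi)=B_\lambda^{-1}\sum_{y\in Y^\circ(K)}\Psi(e^{-\lambda}y).
\]
By the product formula for the $u_j$, it vanishes unless all $A_j\gg1$. So it is supported in a translate of $\Lambda^\vee$.

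\begin{lemma}\label{lem:param}
Let $Y$ run through the finitely many classes of universal torsors with adelic points. There are functions $\Psi_{Y,s}$ on $Y(\Ad)$, nonnegative for real $s$, such that
\begin{equation}\label{eq:Z}
Z(s)=\sum_Y\int e^{-\langle\lambda,sL+K_X\rangle}\theta(\lambda;\Psi_{Y,s})\dd\lambda
\end{equation}
whenever either side converges at $\Re s$. Each $\Psi_{Y,s}$ is a finite sum of weights $w_s\otimes\one_\Omega$. The sets $\Omega$ and the supports of the $w_s$ do not depend on $s$. The $w_s$ are entire in $s$, and $\|w_s\|\ll1+|s|$ in vertical strips.
\end{lemma}

\begin{proof}
By descent \cite{CTS}, $G(K)$ is the disjoint union of the sets $Y^\circ(K)/\NS(K)$. Regard $L$ as a character of $\NS$. Its pullback to $Y$ is trivial, so the metric gives a positive function $h=\prod_vh_v$ on $Y(\Ad)$. This function induces $H$ on $Y(K)$ and satisfies $h(ry)=|L(r)|_\Ad\,h(y)$ for $r\in\NS(\Ad)$.

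Write the Tamagawa measure on $\NS(\Ad)$ as $\prod_v\mathrm dr_v$, where almost all maximal compact subgroups have volume $1$. The space $Y(K_v)$ is a principal $\NS(K_v)$-bundle over a compact open subset of $X(K_v)$. Hence there is a compactly supported $\Phi_v\ge0$, smooth or locally constant, with $\int\Phi_v(r_v^{-1}y)\dd r_v=1$ for all $y$. For almost all $\p$, properness and Lang's theorem allow us to take the indicator function of $\mathcal Y(\OO_\p)$. With $\Phi=\prod_v\Phi_v$, unfolding gives
\[
Z(s)=\sum_Y\int_{\NS(\Ad)/\NS(K)}|L(r)|_\Ad^{-s}\sum_{y\in Y^\circ(K)}(\Phi h^{-s})(r^{-1}y)\dd r.
\]
Write $r=r_1e^\lambda$ and $\mathrm dr=\mathrm dr_1\dd\lambda$, with $r_1$ in the norm one subgroup. That subgroup has a relatively compact fundamental domain $\mathcal F$ modulo $\NS(K)$. We obtain \eqref{eq:Z} with
\begin{equation}\label{eq:Psi}
\Psi_{Y,s}(y)=h(y)^{-s}\int_{\mathcal F}\Phi(r_1^{-1}y)\dd r_1.
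\end{equation}
At almost all $\p$, the dependence on $y_\p$ is through the indicator function of $\mathcal Y(\OO_\p)$. At the other primes it is compactly supported and uniformly locally constant. This gives the decomposition into weights.
\end{proof}

Until Section~\ref{sec:completion}, we fix $Y$ and $\Omega$. We let $\Psi=w\otimes\one_\Omega$, where $\|w\|\le1$ and $w$ is supported in a fixed compact set. After multiplying $u$ by a constant and adjusting $\gamma$, we may assume that $u$ is integral on $\Omega$.

\section{Arithmetic functions}\label{sec:functions}

Let $\OO=\prod_j\OO_{K_j}$. By an ideal of $\OO$ we mean a tuple of nonzero ideals. Let $\Sigma$ be a sufficiently large finite set of primes. Outside $\Sigma$, the fields $K$ and $K_j$ are unramified, the data of Section~\ref{sec:torsors} have good reduction, and $\Omega_\p=\mathcal Y(\OO_\p)$. Each $\Omega_\p$ is stable under a compact open subgroup of $\tG(K_\p)$, which is $\tG(\OO_\p)$ for $\p\notin\Sigma$.

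For $\xi\in V^*(K)$ and $u\in\tT(K_\p)$, define
\[
W_\p(\xi,u)=|u^{\kappa-1}|_\p\int_{V(K_\p)}\one_{\Omega_\p}(\xx,u)\,\psi_\p(\xi(\xx))\dd\xx,\qquad W=\prod_\p W_\p.
\]
Then $|W_\p(\xi,u)|\le W_\p(0,u)$ and $\int W_\p(0,u)\dd u=\vol(\Omega_\p)$. Since $\Omega$ is stable under an open group of translations, $W(\xi,u)$ vanishes unless $\xi$ lies in a fixed lattice $\Xi\subset V^*(K)$. From now on, $\xi\in\Xi$ and $u$ is integral.

\begin{lemma}\label{lem:constancy}
Let $k=v_\p(N(u))$. If $k=0$ and $\p\notin\Sigma$, then $W_\p(\xi,u)=1$. In all cases, $|W_\p(\xi,u)|\le\N\p^{C(k+1)}$, and $W_\p(\xi,u)$ is unchanged when $u$ is altered modulo $\p^{C(k+1)}$.
\end{lemma}

\begin{proof}
In the first case, the fiber of $\Omega_\p$ over $u$ is $V(\OO_\p)$. In general, $N(u)^C\xx$ is regular on $Y$. Hence the coordinates of $\xx$ have valuation at least $-C(k+1)$ on the fiber, which gives the bound. Let $r\equiv1$ modulo $\p^{C'(k+1)}$, with $C'$ large. Then \eqref{eq:action} preserves $\Omega_\p$, and it moves $\xx$ by a translation that also preserves $\Omega_\p$. So the fibers over $u$ and $ur$ coincide.
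\end{proof}

We call $\p$ \emph{simple} for $u$ if $v_\p(N(u))=1$. In this case, exactly one $u_j$ is divisible by a prime $\Pfr$ above $\p$. This prime is unique and has degree one over $\p$, so it embeds $K_j$ in $K_\p$.

\begin{lemma}\label{lem:simple}
Let $\p\notin\Sigma$ be simple for $u$, with $\Pfr\mid u_j$. Uniformly in $\xi$, $u$ and $\p$,
\begin{equation}\label{eq:simple}
W_\p(\xi,u)=\psi_\p(\xi_z(c_{j0}))\prod_{l=1}^n\one_{v_\p(\xi_z(c_{jl}))\ge-\mu_{jl}}+O(\N\p^{-1/2}).
\end{equation}
\end{lemma}

\begin{proof}
Put $q=\N\p$, and let $\varpi$ be a uniformizer. Let $\eta=\xi_z$, with $z$ evaluated at the given $u$. Let $\Omega'\subset\Omega_\p$ be the set lying over $u\tT(\OO_\p)$. The group $\tT(\OO_\p)$ fixes $\vv$ and permutes the fibers of $\Omega'$ transitively, preserving their measures. As $u\tT(\OO_\p)$ has measure $q^{-1}(1+O(q^{-1}))$, \eqref{eq:xiz} gives
\[
W_\p(\xi,u)=q(1+O(q^{-1}))\int_{\Omega'}\psi_\p(\eta(\vv))\,|\omega|.
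\]

Let $\mathcal D\subset Y_{K_j}$ be the preimage of the chosen geometric component of $D_j$. It is geometrically irreducible, and is defined by a coordinate $y$ of $u_j$. Choose a smooth dense affine open subset $\mathcal D^\circ\subset\mathcal D$ that avoids the other boundary components. The functions $\phi_l=\ell_{jl}/y^{\mu_{jl}}$ are regular near $\mathcal D^\circ$.

The points of $\Omega'$ that do not reduce into $\mathcal D^\circ$ have measure $O(q^{-2})$. On the others, write $y=\varpi\zeta$. They are the $\OO_\p$-points of a smooth scheme with special fiber $\mathcal D^\circ\times\Gm$. All its residue discs have the same measure. By the Lang--Weil estimate, their total measure is $q^{-1}(1+O(q^{-1/2}))$. We have
\[
\eta(\vv)=\eta(c_{j0})+\sum_{l=1}^n\eta(c_{jl})\varpi^{\mu_{jl}}\cdot\zeta^{\mu_{jl}}\phi_l.
\]
If all $\eta(c_{jl})\varpi^{\mu_{jl}}$ with $l\ge1$ are integral, then \eqref{eq:simple} follows.

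Otherwise, the sum over $l$ is $\varpi^{-k}f$, where $k\ge1$ and $f=\sum_l\alpha_l\zeta^{\mu_{jl}}\phi_l$ with a primitive vector $\alpha\in\OO_\p^n$. By Lemma~\ref{lem:basis}, the constant $1$ and the functions $\zeta^{\mu_{jl}}\phi_l$ with $l\ge1$ are linearly independent on $\mathcal D^\circ\times\Gm$. So the differentials of the latter are linearly independent over the constants, and they remain so modulo all $\p\notin\Sigma$. Hence the reduction $\overline f$ has $\mathrm d\overline f\ne0$.

If $k\ge2$, the integral vanishes on each residue disc where $\mathrm d\overline f$ does not vanish. The other discs form a proportion $O(q^{-1})$. If $k=1$, we have an additive character sum of a nonconstant function on a geometrically irreducible variety. Both have bounded degree, and the characteristic is large. The Weil--Deligne bound \cite{Del,Katz} says that such a sum is $O(q^{-1/2})$ times its number of terms. In both cases, $W_\p(\xi,u)\ll q^{-1/2}$.
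\end{proof}

For an ideal $\afr$ of $\OO$, let $W_\p^+(\afr)$ be the maximum of $W_\p(0,u)$ over the generators $u$ of $\afr$ at $\p$, and let $W^+=\prod_\p W_\p^+$. Let $E(\afr)$ be the product, over the primes $\p$ dividing the relative norm $N(\afr)$, of
\[
E_\p(\afr)=\begin{cases}C\,\N\p^{-1/2},&\p\notin\Sigma,\ v_\p(N(\afr))=1,\\ 1+W_\p^+(\afr),&\text{otherwise.}\end{cases}
\]
Here $C$ is the implied constant in \eqref{eq:simple}. By Lemmas~\ref{lem:constancy} and \ref{lem:simple},
\begin{equation}\label{eq:majorant}
W^+(\afr)\ll\sum_{\bfr\mid\afr}E(\bfr).
\end{equation}

\begin{lemma}\label{lem:E}
There is $\delta>0$ such that $\sum_\afr E(\afr)\N\afr^{\delta-1}$ converges.
\end{lemma}

\begin{proof}
Take a log resolution of the divisor of $N(u)$. For small $\delta$, it shows that $\int_{\Omega_\p}|N(u)|_\p^{-4\delta}|\omega|$ is finite for each $\p$. By Denef's formula \cite{Den}, this integral is bounded uniformly in $\p$. Since the divisor is reduced, the subset of $\Omega_\p$ where $v_\p(N(u))\ge2$ has measure $O(\N\p^{-2})$.

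Let $\afr$ be supported above $\p$. The function $W_\p(0,\cdot)$ is invariant under a subgroup of bounded index in the local units. So $W_\p^+(\afr)/\N\afr$ is at most a constant times the measure of the part of $\Omega_\p$ where $u$ generates $\afr$. H\"older's inequality now gives
\[
\sum_{\substack{\afr\mid\p^\infty\\ v_\p(N(\afr))\ge2}}W_\p^+(\afr)\N\afr^{\delta-1}\ll\N\p^{-3/2}.
\]
Hence the Euler factor of our series at $\p$ is $1+O(\N\p^{\delta-3/2})$.
\end{proof}

We will combine this with the standard estimate
\begin{equation}\label{eq:box}
\#\{u_j\in\afr_j:0<|u_j|\le A\}\ll A^{d_j}/\N\afr_j,
\end{equation}
which holds for all $A>0$ and all nonzero ideals $\afr_j\subset\OO_{K_j}$.

\section{The first summation}\label{sec:first}

We begin with an upper bound of the correct order of magnitude, obtained by the usual comparison of a lattice point count with a volume.

\begin{lemma}\label{lem:upper}
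There is a compact neighborhood $\mathcal U$ of $1$ in $\tG(K_\infty)$ such that
\[
\theta(\lambda;\one_{\mathcal C}\otimes\one_\Omega)\ll\vol(\mathcal C\,\mathcal U)
\]
for all $\lambda$ and all compact $\mathcal C\subset Y(K_\infty)$. In particular, $\theta(\lambda;\Psi)\ll1$.
\end{lemma}

\begin{proof}
Choose a compact neighborhood $\mathcal U\times\mathcal U_f$ of $1$ in $\tG(\Ad)$ whose left translates under $\tG(K)$ are disjoint, and such that $\Omega\,\mathcal U_f=\Omega$. The number of points counted is at most a constant times the left Haar measure $\mathrm d\xx\dd^\times u$ of the part of $e^\lambda\mathcal C\,\mathcal U\times\Omega$ where every $u_j$ has idelic norm $\asymp1$. On this part, we may multiply the measure by $|u^{\kappa-1}N(u)|_\Ad\asymp1$.

The archimedean integral then contributes $O(B_\lambda\vol(\mathcal C\,\mathcal U))$. For a fixed archimedean component, the finite integral is $\ll\sum_\afr W^+(\afr)/\N\afr$, where each $\N\afr_j$ is determined up to a bounded factor. This sum is $O(1)$ by \eqref{eq:majorant} and Lemma~\ref{lem:E}.
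\end{proof}

For $R\ge2$, call a function $f$ on $\prod_jK_j\otimes_\QQ\RR$ \emph{$R$-regular} if $\|f\|\le R$ and all conjugates of all $u_j$ have absolute value in $[R^{-1},R]$ on its support.

\begin{prop}\label{prop:first}
For each $R\ge2$, there are $R^C$-regular functions $f_\xi$, independent of $\lambda$, such that
\[
\theta(\lambda;\Psi)=\sum_{\substack{\xi\in\Xi\\|\xi|\le R^C}}\ \prod_jA_j^{-d_j}\sum_{u\in\OO}f_\xi(e^{-\lambda}u)W(\xi,u)+O(R^{-\delta}).
\]
Furthermore, $\int f_0\dd u=\int w\,|\omega|+O(R^{-\delta})$.
\end{prop}

\begin{proof}
Mollify $w$ at scale $1/R$ in a fixed finite set of charts. Multiply the result by a smooth cutoff that vanishes if some conjugate of some $u_j$ has absolute value at most $1/R$, and equals $1$ if all of them are at least $2/R$. Call the product $w_R$.

The difference $w-w_R$ is bounded and supported in a fixed compact set. It is $O(1/R)$ outside a subset $\mathcal C$ of this set on which the archimedean norm of $N(u)$ is $O(1/R)$. The same norm bound holds on $\mathcal C\,\mathcal U$, which therefore has volume $O(R^{-\delta})$. By Lemma~\ref{lem:upper}, replacing $w$ by $w_R$ changes $\theta$ by $O(R^{-\delta})$. It changes $\int w\,|\omega|$ by at most the same order.

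On the support of $w_R$, we have $|\xx|\ll R^C$. The vector fields $\partial/\partial\xx$ and $\partial/\partial u$ become regular on $Y$ after multiplication by a power of $N(u)$. So every derivative of $w_R$ of fixed order in the coordinates $(\xx,u)$ is $O(R^C)$. By partial integration, the function
\[
f_\xi(u)=|u^{\kappa-1}|_\infty\int_{V(K_\infty)}w_R(\xx,u)\,\psi_\infty(\xi(\xx))\dd\xx
\]
satisfies $\|f_\xi\|\ll R^C(1+|\xi|)^{-dn-1}$. Poisson summation over $\xx\in V(K)$ and the product formula give the stated expression, with $\xi$ running through all of $\Xi$.

By \eqref{eq:majorant}, \eqref{eq:box} and Lemma~\ref{lem:E}, the sum of $W(0,u)$ over $0<|u_j|\ll A_j$ is $O(\prod_jA_j^{d_j})$. Hence the terms with $|\xi|>R^C$ contribute $O(1/R)$ once $C$ is large.
\end{proof}

\section{The remaining summations}\label{sec:remaining}

\subsection{Weyl sums}

We use the following form of Weyl's inequality. It is the case $\RR/\ZZ$ of \cite[Theorem~8.6]{GT}, as corrected in the erratum; see also Proposition~2.2 of the erratum.

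Let $p$ be a real polynomial of bounded degree in boundedly many variables, and let $R\ge2$. Suppose that the mean of $\ee(p)$ over the integer points of $\prod_i[1,L_i]$ has absolute value at least $1/R$. Then either some $L_i\le R^C$, or there is an integer $1\le h\le R^C$ with the following property: the coefficient of each nonconstant monomial $\prod_iy_i^{\nu_i}$ in $hp$ lies within $R^C\prod_iL_i^{-\nu_i}$ of an integer.

\begin{lemma}\label{lem:weyl}
Let $I'\subset J$ be nonempty, with $n_j\neq0$ for all $j\in I'$. Put
\[
m=\prod_{j\in I'}N_j(u_j)^{|n_j|},\qquad M=\prod_{j\in I'}A_j^{|n_j|d_j/d}.
\]
Let $\alpha_1,\dots,\alpha_{k_0}\in K$, with $k_0\ll1$, and let $R\ge2$. Let $f$ satisfy $\|f\|\le R$ and vanish outside $|u|\le R$. Suppose that
\[
\Big|\prod_{j\in I'}A_j^{-d_j}\sum_{(u_j)_{j\in I'}}f((u_j/A_j)_j)\,\ee\Big(\Tr\sum_{k=1}^{k_0}\alpha_km^k\Big)\Big|\ge\frac1R,
\]
where the sum runs over a residue class modulo a positive integer $q\le R$. Then either $A_j\le R^C$ for some $j\in I'$, or there are an integer $1\le h\le R^C$ and $\beta_k\in\OO_K$ with
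\[
|h\alpha_k-\beta_k|\le R^CM^{-k}\qquad(1\le k\le k_0).
\]
\end{lemma}

\begin{proof}
Let $y=(y_i)$ be coordinates for integral bases of the $\OO_{K_j}$, and write the phase as $\ee(p(y))$. Assume that all $A_j$ exceed a large power of $R$. Cut the range of summation into boxes with sides about $A_jR^{-C}$, and replace $f$ by a constant on each. For some box, the mean of $\ee(p)$ over the residue class has absolute value at least $R^{-C}$. Parameterize its points by $y=y^0+qy'$ with $1\le y_i'\le L_i$. Then $|y_i^0|\le R^CL_i$.

By Weyl's inequality, $hp(y^0+qy')$ is the sum of a constant, an integral polynomial, and a polynomial with coefficients $O(R^C\prod_iL_i^{-\nu_i})$. Substitute $y'=(y-y^0)/q$ and multiply $h$ by $q^{\deg p}$. This gives a decomposition of the same kind for $hp(y)$.

The powers $m^k$ have different degrees. So the coefficients of $p$ are the numbers $\Tr(\alpha_kc)$, where $c$ runs through the coefficients of $m^k$. For the corresponding monomials, $\prod_iL_i^{\nu_i}\ge R^{-C}M^k$. Hence $\Tr(h\alpha_kc)$ is within $R^CM^{-k}$ of an integer.

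For fixed $k$, the elements $c$ span $K$ over $\QQ$. Indeed, the values of $m^k$ include $\beta^e$ for a fixed $e\ge1$ and all $\beta\in\OO_K$, and these powers span $K$. The claim follows after multiplying $h$ by a constant.
\end{proof}

\subsection{Summation over the large variables}

Let $I\subset J$ be nonempty, let $R,P\ge2$, and let $\Theta\ge1$. Fix an $R$-regular function $f$ and $\xi\in\Xi$ with $|\xi|\le R$. For each $j\notin I$, fix $u_j\in\OO_{K_j}$ with $0<|u_j|\le R$, and fix $A_j\in[R^{-1},R]$. We consider those $\lambda$ that give these values of $A_j$ and satisfy $P\le A_j\le P^\Theta$ for $j\in I$. Put
\[
\mathcal S(\lambda)=\prod_{j\in I}A_j^{-d_j}\sum_{(u_j)_{j\in I}}f(e^{-\lambda}u)W(\xi,u).
\]

\begin{prop}\label{prop:key}
There is a number $\mathcal S_0$, the same for all these $\lambda$, such that
\[
\mathcal S(\lambda)=\mathcal S_0+O_\Theta(R^CP^{-\delta}).
\]
Here $C$ and $\delta$ do not depend on $\Theta$. If $I=J$, we may take $\mathcal S_0=0$ for $\xi\ne0$, and $\mathcal S_0=\int f\dd u\prod_\p\vol(\Omega_\p)$ for $\xi=0$.
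\end{prop}

\begin{proof}
\emph{Step 1: Preparations.} Put
\[
I_\pm=\{j\in I:\pm n_j>0\},\qquad m_\pm=\prod_{j\in I_\pm}N_j(u_j)^{|n_j|}.
\]
By \eqref{eq:z}, we have $z=z_1m_+/m_-$ for a constant $z_1\in K^\times$ of height at most $R^C$. For $j\in I$ and $0\le l\le n$, consider the Laurent polynomial
\[
F_{jl}=\xi_z(c_{jl})\in K_j[z,z^{-1}].
\]
If $I_+\cup I_-=\emptyset$, we substitute $z=z_1$ and regard $F_{jl}$ as a constant polynomial.

Choose a positive integer $q_0\le R^C$ that is divisible by the primes in $\Sigma$ and by the norms of the fixed $u_j$. We also require that $z_1$ and all nonzero coefficients of the $F_{jl}$ be units away from $q_0$. Define
\[
\nu_j\Big(\sum_kb_kz^k\Big)=\min\{kn_j:b_k\ne0\},\qquad\nu_j(0)=\infty.
\]
If $\p\nmid q_0$ is simple for $u$, with $\Pfr\mid u_j$, then $v_\p(z)=n_j$. Therefore,
\begin{equation}\label{eq:nu}
v_\p(F_{jl}(z))\ge\nu_j(F_{jl}),\quad\text{with equality if $n_j\neq0$ or $F_{jl}$ is constant.}
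\end{equation}

\emph{Step 2: Replacing $W$ by a model.} A \emph{model} is a family of functions $M_\p(u)$, for $\p\nmid q_0$, with the following properties.
\begin{itemize}
\item We have $|M_\p|\le1$, and $M_\p$ is locally constant in the sense of Lemma~\ref{lem:constancy}.
\item If $\p\nmid N(u)$, then $M_\p(u)=1$.
\item If $\p$ is simple for $u$, then $M_\p(u)$ is the main term of \eqref{eq:simple}.
\end{itemize}
The values for $v_\p(N(u))\ge2$ are at our disposal, and we choose them in Step 3. For any model, $W_\p-M_\p$ vanishes if $\p\nmid N(u)$, and is bounded by $E_\p(u\OO)$ otherwise. We expand
\[
W=\sum_{\efr}\ \prod_{\p\mid q_0}W_\p\prod_{\p\mid\efr}(W_\p-M_\p)\prod_{\p\nmid q_0\efr}M_\p,
\]
where $\efr$ runs through the squarefree divisors of $N(u)$ that are coprime to $q_0$. Put $\qfr=q_0\efr$. Sort the terms by the part $\afr$ of $(u_j\OO_{K_j})_{j\in I}$ that lies above $\qfr$. This part determines $\efr$.

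Let $\afr_0$ be the ideal generated by the fixed variables, so that $\N\afr_0\le R^C$. A term belonging to $\afr$ is $O(R^CE(\afr\afr_0))$, where $R^C$ accounts for the primes dividing $q_0$. By \eqref{eq:box} and Lemma~\ref{lem:E}, for any $Q\ge1$ the terms with $\N\afr>Q$ contribute
\begin{equation}\label{eq:tail}
\ll R^C\sum_{\N\afr>Q}\frac{E(\afr\afr_0)}{\N\afr}\ll R^CQ^{-\delta}
\end{equation}
to $\mathcal S(\lambda)$.

For $\N\afr\le Q$, split the sum into residue classes modulo $q=(q_0\N\afr)^C$, with $C$ a large integer. By Lemma~\ref{lem:constancy}, the factors at $\p\mid\qfr$ are constant on each class. Put $R_1=(RQ)^C$, with $C$ so large that $q\le R_1$. Up to \eqref{eq:tail}, $\mathcal S(\lambda)$ is now a linear combination of at most $R_1$ sums
\[
\mathcal T=\prod_{j\in I}A_j^{-d_j}\sum_{(u_j)_{j\in I}\equiv u^0\ (q)}f(e^{-\lambda}u)\prod_{\p\nmid\qfr}M_\p(u).
\]
The coefficients are bounded by $R_1$ and independent of $\lambda$. In each such sum, the part of $u_j$ above $\qfr$ is the fixed ideal $\afr_j$. We will prove that
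\begin{equation}\label{eq:T}
\mathcal T=\mathcal T_0+O_\Theta(R_1^CP^{-\delta}),
\end{equation}
with $\mathcal T_0$ independent of $\lambda$. The first assertion then follows by taking $Q$ to be a small power of $P$.

Put $R_2=P^{\delta_2}$, with $\delta_2$ so small that all powers $R_2^C$ below are less than $P^{1/2}$. We may assume that $R_2$ exceeds a large fixed power of $R_1$, since otherwise \eqref{eq:T} is trivial.

\emph{Step 3: Four cases.} The case distinction does not depend on $\lambda$ or $\afr$.

\emph{Case 1: $\nu_j(F_{jl})<-\mu_{jl}$ for some $j\in I$ and $l\ge1$.} Put $M_\p(u)=0$ when $v_\p(N(u))\ge2$. In a nonzero term of $\mathcal T$, the element $u_j$ is squarefree away from $\qfr$. Moreover, the inequality in \eqref{eq:nu} is strict at each of its prime factors there.

If $n_j\ne0$ or $F_{jl}$ is constant, there is no such prime. Then $u_j$ has absolute norm at most $Q$. This is impossible, since all its conjugates have absolute value at least $P/R$.

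Otherwise, $z$ does not depend on $u_j$, but it depends on another variable with index in $I$. So $F_{jl}(z)$ vanishes for a proportion $O(R^C/P)$ of the other variables. When it does not vanish, $u_j\afr_j^{-1}$ divides its numerator ideal. The divisor bound and the unit theorem then leave $O_{\Theta,\epsilon}(P^\epsilon)$ values of $u_j$. Thus \eqref{eq:T} holds with $\mathcal T_0=0$.

\smallskip
In the remaining cases, \eqref{eq:nu} shows that all indicator functions in \eqref{eq:simple} equal $1$. The main term of \eqref{eq:simple} is then $\psi_\p(F_j(z))$, where the \emph{polar part} $F_j$ consists of the terms $b_kz^k$ of $F_{j0}$ with $kn_j<0$.

For each sign, let $F_\pm$ be one of the $F_j$ with $j\in I_\pm$ that has coefficients in $K$. If there is none, let $F_\pm=0$. Call $I_\pm$ \emph{coherent} if $F_j=F_\pm$ for all $j\in I_\pm$. We use the model
\[
M_\p=\psi_\p(F_+(z)+F_-(z))\,M_\p^+M_\p^-.
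\]
Here $M_\p^\pm=1$ if $I_\pm$ is coherent. If it is not, let $k_\pm=v_\p(\prod_{j\in I_\pm}N_j(u_j))$ and put
\[
M_\p^\pm=\begin{cases}1,&k_\pm=0,\\ \psi_\p(F_j(z)-F_\pm(z)),&k_\pm=1,\ \Pfr\mid u_j,\ j\in I_\pm,\\ 0,&k_\pm\ge2.\end{cases}
\]
This is a model, because $F_\pm(z)$ is integral at $\p$ when $k_\pm=0$.

Put $F=F_++F_-$. By \eqref{eq:reciprocity},
\[
\prod_{\p\nmid\qfr}\psi_\p(F(z))=\ee(\Tr F(z))\prod_{\p\mid\qfr}\psi_\p(-F(z)).
\]
The coefficients of $F$ have bounded denominators, so the last product is constant on our residue class. Since $z$ is invariant under $e^\lambda$, the factor $\ee(\Tr F(z))$ is a function of $e^{-\lambda}u$ that does not depend on $\lambda$. We absorb both factors into $f$, which remains $R^C$-regular.

\emph{Case 2: $I_+$ and $I_-$ are coherent.} Now $\mathcal T$ is a Riemann sum of $f$ with mesh $O(q/P)$. So \eqref{eq:T} holds, with $\mathcal T_0$ the corresponding integral times the density of the residue class. This does not depend on $(A_j)_{j\in I}$.

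\emph{Case 3: Exactly one of $I_+,I_-$ is coherent.} Replacing $z$ by $z^{-1}$ if necessary, assume that this is $I_+$. Put $M=\prod_{j\in I_+}A_j^{n_jd_j/d}$. By \eqref{eq:balance},
\begin{equation}\label{eq:sizes}
\prod_{j\in I_-}A_j^{|n_j|d_j/d}\le R^CM.
\end{equation}
In particular, $I_+\ne\emptyset$, and $|m_-|\le R^CM$ on the support of $f$.

For $j\in I_-$, write $F_j-F_-=\sum_{k\ge1}b_{jk}z^k$. Fix all variables outside $I_+$. The product $\prod_{\p\nmid\qfr}M_\p^-$ vanishes unless $\prod_{j\in I_-}N_j(u_j)$ is squarefree away from $\qfr$. In that case, the Chinese remainder theorem gives $\alpha_k\in K$ such that
\begin{equation}\label{eq:alpha}
\alpha_k\equiv b_{jk}z_1^km_-^{-k}\pmod{\OO_\p}\qquad(\p\nmid\qfr,\ \Pfr\mid u_j,\ j\in I_-),
\end{equation}
and such that $\alpha_k$ is integral at all other primes. Then $m_-^k\alpha_k\in\OO_K$, and \eqref{eq:reciprocity} gives
\begin{equation}\label{eq:phase}
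\prod_{\p\nmid\qfr}M_\p^-=\ee\Big(\Tr\sum_{k\ge1}\alpha_km_+^k\Big).
\end{equation}

Suppose that the normalized sum over the variables in $I_+$ has absolute value at least $1/R_2$. By Lemma~\ref{lem:weyl}, there are $1\le h\le R_2^C$ and $\beta_k\in\OO_K$ such that the integers $r_k=m_-^k(h\alpha_k-\beta_k)\in\OO_K$ satisfy $|r_k|\le R_2^C$. By \eqref{eq:alpha},
\[
r_k\equiv hb_{jk}z_1^k\pmod\Pfr\qquad(\Pfr\mid u_j,\ \Pfr\nmid\qfr,\ j\in I_-).
\]
If we had $r_k=hb_{jk}z_1^k$ for all $j$ and $k$, then the $F_j$ with $j\in I_-$ would be equal and defined over $K$. So $I_-$ would be coherent. Hence, for some $j$, the squarefree ideal $u_j\afr_j^{-1}$ divides the numerator of a nonzero number of height at most $R_2^C$. This contradicts the size of $u_j$. Thus every inner sum is smaller than $1/R_2$, and \eqref{eq:T} holds with $\mathcal T_0=0$.

\emph{Case 4: Neither $I_+$ nor $I_-$ is coherent.} Under hypothesis (a), we have $F_j=0$ for all $j\in I_+$. So this case occurs only under hypothesis (b), where all $K_j=K$. With the notation of Case 3, there are then $j_0,j_1\in I_-$ and $k_1\ge1$ such that all $b_{j_0k}$ vanish, while $b_{j_1k_1}\neq0$.

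For fixed variables in $I_+$, the analogue of \eqref{eq:phase} shows that $\prod_{\p\nmid\qfr}M_\p^+$ is either zero or a polynomial phase in the variables in $I_-$. Its degree is less than a constant $e$. On each progression $u_{j_0}+q\ZZ$, we apply Weyl differencing $e$ times, which removes this phase. We then sum over the progressions and the other variables using H\"older's inequality. With $\varphi(u)=f(e^{-\lambda}u)\prod_{\p\nmid\qfr}M_\p^-(u)$, this gives
\begin{equation}\label{eq:differenced}
|\mathcal T|^{2^e}\ll R_1^CA_{j_0}^{-e}\sum_{\substack{\mathbf g\in\ZZ^e\\|\mathbf g|\le R_1A_{j_0}}}\ \prod_{j\in I}A_j^{-d}\sum_{(u_j)_{j\in I}\equiv u^0\ (q)}\Delta_{\mathbf g}\varphi(u).
\end{equation}
Here $\Delta_{\mathbf g}\varphi$ is the product, over $\varepsilon\in\{0,1\}^e$, of the values of $\varphi$ with $u_{j_0}$ replaced by $u_{j_0}+q\,\varepsilon\cdot\mathbf g$, conjugated when $|\varepsilon|=\sum_i\varepsilon_i$ is odd. The differenced sum on each progression is nonnegative. This allowed us to include the values of $(u_j)_{j\in I_+}$ for which $\prod M_\p^+=0$.

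Fix $\mathbf g$ and the variables outside $I_+$. The sum over the variables in $I_+$ either vanishes, or has the form in Lemma~\ref{lem:weyl} with coefficients
\[
\alpha_k'=\sum_\varepsilon(-1)^{|\varepsilon|}\alpha_k(u_{j_0}+q\,\varepsilon\cdot\mathbf g).
\]
Let $m'$ be $m_-$ with the power of $u_{j_0}$ removed. Since the $b_{j_0k}$ vanish, $m'^k\alpha_k'$ is integral. By \eqref{eq:sizes}, $|m'|\le R^CM/P$.

Suppose that the normalized inner sum has absolute value at least $1/R_2$. By Lemma~\ref{lem:weyl}, there are $1\le h\le R_2^C$ and $\beta_k\in\OO_K$ such that all conjugates of the integer $m'^k(h\alpha'_k-\beta_k)$ have absolute value less than $1$. So $h\alpha'_k\in\OO_K$. By \eqref{eq:alpha}, the ideal $u_{j_1}\afr_{j_1}^{-1}$ then divides the numerator of
\[
h\sum_\varepsilon(-1)^{|\varepsilon|}(u_{j_0}+q\,\varepsilon\cdot\mathbf g)^{-k_1|n_{j_0}|}.
\]
The sum over $\varepsilon$ is a nonzero rational function of $(u_{j_0},\mathbf g)$. It vanishes for a proportion $O(R_1^C/P)$ of these arguments. For all other arguments, the divisor bound leaves $O_{\Theta,\epsilon}(R_2^CP^\epsilon)$ values of $u_{j_1}$. Therefore \eqref{eq:differenced} is
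\[
\ll_{\Theta,\epsilon}R_1^C(R_2^{-1}+R_2^CP^{\epsilon-1}),
\]
and \eqref{eq:T} holds with $\mathcal T_0=0$.

\emph{Step 4: The case $I=J$.} If $I_+\cup I_-$ is empty, then $\chi$ is trivial and $z=1$. So the $F_{jl}(z)$ are always the functions $\xi_z(c_{jl})$ on $G$. Suppose that we are in Case 2. For every $j$, \eqref{eq:xiz} gives
\[
\xi(\xx)-F(z)=(F_{j0}(z)-F(z))+\sum_{l=1}^nF_{jl}(z)\ell_{jl}.
\]
The first term has $\ord_j\ge0$ by coherence. The other terms have $\ord_j\ge0$ because we are not in Case 1. So $\xi(\xx)-F(z)$ is regular on the projective variety $X$, and hence constant. This forces $\xi=0$. For $\xi\ne0$, all $\mathcal T_0$ therefore vanish.

For $\xi=0$, we are in Case 2 with $M_\p=1$. Each Riemann sum was replaced by the adelic integral of its summand. The bound \eqref{eq:tail} also holds for these integrals. Restoring the terms with $\N\afr>Q$ gives
\[
\int f\dd u\prod_\p\int W_\p(0,u)\dd u=\int f\dd u\prod_\p\vol(\Omega_\p).\qedhere
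\]
\end{proof}

Write $\int\Psi=\int w\,|\omega|\prod_\p\vol(\Omega_\p)$ for the Tamagawa integral of $\Psi$.

\begin{prop}\label{prop:invariance}
For every $c>0$, there is $\delta>0$ such that the following hold, with implied constants depending on $c$. Let $\lambda$ lie in a fixed translate of $\Lambda^\vee$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that $|\lambda-\lambda'|\ll1$, and that for each $j$ either $A_j(\lambda')=A_j(\lambda)$ or $A_j(\lambda)\ge B_\lambda^c$. Then $\theta(\lambda';\Psi)=\theta(\lambda;\Psi)+O(B_\lambda^{-\delta})$.
\item If $A_j(\lambda)\ge B_\lambda^c$ for all $j$, then $\theta(\lambda;\Psi)=\int\Psi+O(B_\lambda^{-\delta})$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:upper}, we may assume that $B=B_\lambda$ is large. We have $1\ll A_j\ll B$ for all $j$. Let $\eta>0$ be small. One of the intervals $[B^{c\eta^{i+1}},B^{c\eta^i})$ with $0\le i\le|J|$ contains no $A_j(\lambda)$. Write it as $[R,P^2)$, so that $R=P^{2\eta}$, and put $I=\{j:A_j(\lambda)\ge P^2\}$.

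In (i), we may assume that $\lambda'\ne\lambda$, so that $I\ne\emptyset$. Apply Proposition~\ref{prop:first} to $\lambda$ and $\lambda'$. There are $O(R^C)$ choices for $\xi$ and $(u_j)_{j\notin I}$. For each choice, Proposition~\ref{prop:key} applies to both $\lambda$ and $\lambda'$, with $R^C$ in place of $R$ and with $\Theta\ll_{c,\eta}1$. Hence
\[
\theta(\lambda';\Psi)-\theta(\lambda;\Psi)\ll R^{-\delta}+R^CP^{-\delta}.
\]
The exponents here do not depend on $\eta$, so we may take $\eta=\delta/(4C)$. In (ii), we have $I=J$, and we use the last assertions of the two propositions.
\end{proof}

Let $\varrho_1,\dots,\varrho_p$ generate $\Lambda^\vee$. Since $L$ is big, we can normalize them by $\langle\varrho_i,L\rangle=1$. Put $\sigma_i=\langle\varrho_i,-K_X\rangle>0$. Then $a_L=\max_i\sigma_i$. Fix a point $\lambda_0$ in the interior of $\Lambda^\vee$.

\begin{lemma}\label{lem:limit}
For $r\ge1$ and $\lambda\in r\lambda_0+\Lambda^\vee$, we have $\theta(\lambda;\Psi)=\int\Psi+O(e^{-\delta r})$.
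\end{lemma}

\begin{proof}
Write $\lambda=r\lambda_0+\sum_it_i\varrho_i$ with $t_i\ge0$. Then $\log B_\lambda\asymp r+\max_it_i$. As long as the largest coefficient $t_i$ is at least $r$, decrease it by $1$. Such a step changes only those $A_j$ with $\langle\varrho_i,D_j\rangle>0$, and these satisfy $\log A_j\gg\log B_\lambda$. By Proposition~\ref{prop:invariance}(i), it changes $\theta$ by $O(B_\lambda^{-\delta})$.

Each step lowers $\log B_\lambda$ by at least $\min_i\sigma_i$, so the total change is $O(e^{-\delta r})$. At the end, all $t_i$ are less than $r$, and Proposition~\ref{prop:invariance}(ii) applies.
\end{proof}

\subsection{Completion of the proof}\label{sec:completion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\theta_s(\lambda)=\sum_Y\theta(\lambda;\Psi_{Y,s})$, with $s$ in a vertical strip. By linearity, the preceding estimates hold for $\theta_s$ with an extra factor $1+|s|$. Lemmas~\ref{lem:param} and \ref{lem:upper} show that $Z(s)$ converges for $\Re s>a_L$.

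For $0<\tau\le1$, put $\nabla_i\theta(\lambda)=\theta(\lambda)-\theta(\lambda-\tau\varrho_i)$. By \eqref{eq:Z},
\begin{equation}\label{eq:difference}
Z(s)\prod_{i=1}^p(1-e^{-\tau(s-\sigma_i)})=\int e^{-\langle\lambda,sL+K_X\rangle}\,\nabla_1\cdots\nabla_p\theta_s(\lambda)\dd\lambda.
\end{equation}
On the support of the integrand, we can write $\lambda=\sum_it_i\varrho_i+O(1)$ with $t_i\ge0$. If $B_\lambda$ is large, the largest coefficient satisfies $t_i\gg\log B_\lambda$. Proposition~\ref{prop:invariance}(i) then bounds $\nabla_i\theta_s$ at all points within a bounded distance of $\lambda$. The operators commute, so
\[
\nabla_1\cdots\nabla_p\theta_s(\lambda)\ll(1+|s|)B_\lambda^{-\delta},
\]
uniformly in $\tau$.

On the support, $\langle\lambda,a_LL+K_X\rangle$ is bounded below, and $\log B_\lambda$ grows linearly in $|\lambda|$. After decreasing $\delta$, the right side of \eqref{eq:difference} is therefore holomorphic for $\Re s>a_L-\delta$, and it is $O(1+|s|)$ in vertical strips there.

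We may assume that no $\sigma_i$ lies in $[a_L-2\delta,a_L)$. Near a given point $s$, take $\tau$ to be a small constant multiple of $(1+|s|)^{-1}$. Then $|1-e^{-\tau(s-\sigma_i)}|\gg\tau|s-\sigma_i|$. It follows that $Z(s)$ extends meromorphically to $\Re s>a_L-\delta$, has no pole other than $a_L$, and grows at most polynomially in vertical strips.

The number $b_L$ is the dimension of the face of $\Lambda^\vee$ on which $a_LL+K_X$ vanishes. Triangulating $\Lambda^\vee$, we find that
\[
\int_{\lambda_1+\Lambda^\vee}e^{-\langle\lambda,sL+K_X\rangle}\dd\lambda\asymp(s-a_L)^{-b_L}
\]
as $s$ decreases to $a_L$, for every fixed $\lambda_1$. For real $s$ near $a_L$, the function $\theta_s$ is nonnegative, bounded and supported in a translate of $\Lambda^\vee$. By Lemma~\ref{lem:limit}, it is $\gg1$ on another translate. So the pole has order exactly $b_L$.

Finally, we use the standard Tauberian theorem; see \cite[Appendice~A]{CLT01}. It states that a Dirichlet series with nonnegative coefficients and these analytic properties has summatory function $B^{a_L}P_H(\log B)+O(B^{a_L-\delta'})$ for some $\delta'>0$. Here $P_H$ has degree $b_L-1$ and leading coefficient
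\begin{equation}\label{eq:leading}
\frac{1}{a_L(b_L-1)!}\lim_{s\to a_L}(s-a_L)^{b_L}Z(s).
\end{equation}
For $L=-K_X$, this coefficient is computed in Lemma~\ref{lem:constant} below.
\end{proof}

\section{The leading constant}\label{sec:constant}

Let $L=-K_X$, and let $\rho$ be the rank of $\Pic(X)$. Peyre's constant \cite{Pey03} is
\[
c_{X,H}=\alpha(X)\beta(X)\,\tau_H(X(\Ad)^{\Br}),
\]
where $\tau_H$ is the Tamagawa measure attached to the metric, and
\[
\alpha(X)=\frac1{(\rho-1)!}\int_{\Lambda^\vee}e^{\langle\lambda,K_X\rangle}\dd\lambda,\qquad\beta(X)=|H^1(K,\Pic(X_\Kbar))|.
\]
The Brauer--Manin set $X(\Ad)^{\Br}$ is the closure of $X(K)$ by \cite{San}. We compare $c_{X,H}$ with volumes of universal torsors, following Peyre \cite{Pey98} and Salberger \cite{Sal}.

\begin{lemma}\label{lem:constant}
For $L=-K_X$, the number \eqref{eq:leading} equals $c_{X,H}$.
\end{lemma}

\begin{proof}
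Replace $\lambda$ by $\lambda/(s-1)$ in \eqref{eq:Z}, and let $s$ decrease to $1$. By Lemmas~\ref{lem:upper} and \ref{lem:limit} and dominated convergence, \eqref{eq:leading} equals $\alpha(X)\sum_Y\int\Psi_{Y,1}$.

The measure $h^{-1}|\omega|$ is invariant under $\NS(\Ad)$. So \eqref{eq:Psi} gives
\[
\int\Psi_{Y,1}=\vol(\mathcal F)\int_{Y(\Ad)}\Phi h^{-1}|\omega|.
\]
At each place, $h_v^{-1}|\omega|_v$ is the product of Peyre's local measure on $X(K_v)$ and the measure of an invariant form on the fibers, up to constants whose product is $1$. The convergence factors for $X$ and for $\NS$ are inverse to each other. Since $\Phi$ has integral $1$ on every fiber, the last integral is the $\tau_H$-measure of the image of $Y(\Ad)$ in $X(\Ad)$.

Let $\iota$ be the order of the kernel of $H^1(K,\NS)\to\prod_vH^1(K_v,\NS)$. Ono's formula \cite{Ono} states that $\vol(\mathcal F)=\beta(X)/\iota$. By descent theory \cite{CTS}, an adelic point of $X$ lifts to some universal torsor if and only if it lies in $X(\Ad)^{\Br}$. In that case, it lifts to exactly $\iota$ classes of torsors. Therefore,
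\[
\sum_Y\int\Psi_{Y,1}=\beta(X)\,\tau_H(X(\Ad)^{\Br}).\qedhere
\]
\end{proof}

\begin{thebibliography}{TBTT26}

\bibitem[BM90]{BM} V. V. Batyrev and Yu. I. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. 286 (1990), 27--43.

\bibitem[BT98]{BT} V. V. Batyrev and Yu. Tschinkel, \emph{Manin's conjecture for toric varieties}, J. Algebraic Geom. 7 (1998), 15--53.

\bibitem[Bre01]{Bre} R. de la Bret\`eche, \emph{Compter des points d'une vari\'et\'e torique}, J. Number Theory 87 (2001), 315--331.

\bibitem[CLT01]{CLT01} A. Chambert-Loir and Yu. Tschinkel, \emph{Fonctions z\^eta des hauteurs des espaces fibr\'es}, in: Rational points on algebraic varieties, Progr. Math. 199, Birkh\"auser, 2001, 71--115.

\bibitem[CLT02]{CLT02} A. Chambert-Loir and Yu. Tschinkel, \emph{On the distribution of points of bounded height on equivariant compactifications of vector groups}, Invent. Math. 148 (2002), 421--452.

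\bibitem[CTS87]{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La descente sur les vari\'et\'es rationnelles, II}, Duke Math. J. 54 (1987), 375--492.

\bibitem[Del80]{Del} P. Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem[Den87]{Den} J. Denef, \emph{On the degree of Igusa's local zeta function}, Amer. J. Math. 109 (1987), 991--1008.

\bibitem[Der09]{Der} U. Derenthal, \emph{Counting integral points on universal torsors}, Int. Math. Res. Not. (2009), 2648--2699.

\bibitem[DF14]{DF} U. Derenthal and C. Frei, \emph{Counting imaginary quadratic points via universal torsors, II}, Math. Proc. Cambridge Philos. Soc. 156 (2014), 383--407.

\bibitem[DL15]{DL} U. Derenthal and D. Loughran, \emph{Equivariant compactifications of two-dimensional algebraic groups}, Proc. Edinb. Math. Soc. 58 (2015), 149--168.

\bibitem[DP20]{DP} U. Derenthal and M. Pieropan, \emph{The split torsor method for Manin's conjecture}, Trans. Amer. Math. Soc. 373 (2020); arXiv:1907.09431.

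\bibitem[FMT89]{FMT} J. Franke, Yu. I. Manin and Yu. Tschinkel, \emph{Rational points of bounded height on Fano varieties}, Invent. Math. 95 (1989), 421--435.

\bibitem[FP16]{FP} C. Frei and M. Pieropan, \emph{O-minimality on twisted universal torsors and Manin's conjecture over number fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 757--811.

\bibitem[GT12]{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540; erratum, arXiv:1311.6170.

\bibitem[Kat01]{Katz} N. M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. 7 (2001), 29--44.

\bibitem[Ono63]{Ono} T. Ono, \emph{On the Tamagawa number of algebraic tori}, Ann. of Math. 78 (1963), 47--73.

\bibitem[Pey98]{Pey98} E. Peyre, \emph{Terme principal de la fonction z\^eta des hauteurs et torseurs universels}, Ast\'erisque 251 (1998), 259--298.

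\bibitem[Pey03]{Pey03} E. Peyre, \emph{Points de hauteur born\'ee, topologie ad\'elique et mesures de Tamagawa}, J. Th\'eor. Nombres Bordeaux 15 (2003), 319--349.

\bibitem[Pey21]{Pey21} E. Peyre, \emph{Beyond heights: slopes and distribution of rational points}, in: Arakelov geometry and Diophantine applications, Lecture Notes in Math. 2276, Springer, 2021.

\bibitem[Sal98]{Sal} P. Salberger, \emph{Tamagawa measures on universal torsors and points of bounded height on Fano varieties}, Ast\'erisque 251 (1998), 91--258.

\bibitem[San81]{San} J.-J. Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. 327 (1981), 12--80.

\bibitem[ST16]{ST} J. Shalika and Yu. Tschinkel, \emph{Height zeta functions of equivariant compactifications of unipotent groups}, Comm. Pure Appl. Math. 69 (2016), 693--733.

\bibitem[TBTT26]{TBTT} R. Takloo-Bighash, S. Tanimoto and Yu. Tschinkel, \emph{Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, arXiv:2612.37749.

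\bibitem[TT12]{TT} S. Tanimoto and Yu. Tschinkel, \emph{Height zeta functions of equivariant compactifications of semi-direct products of algebraic groups}, Contemp. Math. 566 (2012), 119--157.

\bibitem[Wan23]{Wang} V. Y. Wang, \emph{Asymptotic growth of translation-dilation orbits}, arXiv:2309.07626.

\end{thebibliography}

\end{document}
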